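# Audible Homogeneity on Spheres and Complex Projective Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a homogeneous metric on a simplest simply connected manifold can be isospectral to an inhomogeneous one, and obtain three rigidity theorems. Every homogeneous metric on a sphere, apart from the Spin(9)-family on $S^{15}$, is determined by at most five eigenvalues and one multiplicity of its equivariant spectrum under a group of order at most 8. In every dimension, $\mathbb{CP}^n$ is determined among Kähler manifolds by its spectrum on functions. Finally, $\mathbb{CP}^2$ is determined by that spectrum among all closed Riemannian manifolds.

---

Isospectral metrics with different local geometries are known on many simply connected manifolds. On spheres, Gordon [G] constructed continuous families in dimensions $\ge 8$, and Schueth [Sch] obtained families on $S^7$ and pairs on $S^5$. Szabó [Sz] announced a stronger phenomenon, his "Striking Examples": a homogeneous metric on $S^{4k-1}$ isospectral to an inhomogeneous one. Arias-Marco and Schueth [AS] proved that these pairs are not isospectral, and recorded as open the question whether any such pair exists on a sphere.

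The known positive results restrict either the dimension or the competing metric. Tanno [T1, T2] showed that the spectrum determines the round $S^n$ for $n\le 6$, and determines $\mathbb{CP}^n$ among Kähler manifolds for $n\le 6$. See [L] for the history of the Kähler problem. Bettiol, Lauret and Piccione [BLP] showed that the homogeneous metrics on these spaces are spectrally distinct from one another.

The results below hold in all dimensions, with the exception of the last, and never assume that the competitor is homogeneous. We first fix notation. Manifolds are smooth, closed and connected, and $\Delta\geq 0$ acts on functions.

Let $\mathbb F$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$, of real dimension $d=1,2,4$, and write $\mathbb R^N=\mathbb F^k$, where $N=dk\ge3$. Let $J_0=\mathrm{id}$, and let $J_1,\dots,J_{d-1}$ be the multiplications by the imaginary units. The group

$$\Gamma=\{\pm J_0,\dots,\pm J_{d-1}\}\tag{0.1}$$

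is $\mathbb Z_2$, $\mathbb Z_4$ or the quaternion group $Q_8$.

The vector fields $X_a(x)=J_ax$, $a\ge1$, are orthonormal on the unit sphere. Given positive numbers $t=(t_1,\dots,t_{d-1})$, let $g_t$ be the metric on $S^{N-1}$ obtained by rescaling $X_a$ to length $t_a^{-1/2}$ and leaving the orthogonal complement unchanged. It is homogeneous and $\Gamma$-invariant. By [Zi], every homogeneous metric on a sphere of dimension $\ge2$ is homothetic to some $g_t$ or to a Spin(9)-invariant metric on $S^{15}$.

Let $\chi_0=1,\chi_1,\dots,\chi_{d-1}$ be the characters of $\Gamma/\{\pm1\}$, and put $A_i=\{a:\chi_i(J_a)=-1\}$. Suppose $\Gamma$ acts isometrically on $M$. We call a function *odd* if $-1\in\Gamma$ reverses its sign, and *of type $i$* if $f\circ\gamma=\chi_i(\gamma)f$ for all $\gamma$. Let $\mu_i(M)$ be the least positive eigenvalue on functions of type $i$. Set

$$\lambda(t)=N-d+\sum_{a\ge1}t_a,\qquad \mu_0(t)=2N,\qquad \mu_i(t)=2(N-d)+4\sum_{a\in A_i}t_a\quad(i\ge1).\tag{0.2}$$

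**Main Theorem 3.1.** *Let $\Gamma$ act isometrically on a manifold $M$ of dimension $N-1$. Assume that:*

1. *$\lambda(t)$ is an eigenvalue on odd functions, of multiplicity at least $N$;*
2. *$\mu_i(M)\ge\mu_i(t)$ for $1\le i\le d-1$, and also for $i=0$ if $N>d$.*

*Then $M$ is equivariantly isometric to $(S^{N-1},g_t)$. In particular, this holds if the two spaces have the same $\Gamma$-equivariant spectrum.*

The action need not be free, and nothing is assumed about the topology or curvature of $M$. Some hypothesis beyond finitely many eigenvalues is necessary, because in dimension $\ge3$ any finite part of the ordinary spectrum can be prescribed [CV].

The next two theorems use only the ordinary spectrum. We normalize $\mathbb{CP}^n$ to have holomorphic sectional curvature 4.

**Main Theorem 4.2.** *For every $n$, a Kähler manifold isospectral to $\mathbb{CP}^n$ is holomorphically isometric to $\mathbb{CP}^n$.*

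**Main Theorem 4.3.** *A Riemannian manifold isospectral to $\mathbb{CP}^2$ is isometric to $\mathbb{CP}^2$.*

These results fall short of a full answer to the question of [AS]. They do not decide it for the ordinary spectrum alone, even for the round sphere of dimension $\ge7$. They show that an example, if one exists, cannot be equivariant under the small group (0.1). For the round sphere they reduce the question to the vanishing of finitely many integrals (Corollary 3.3).

The proof of Main Theorem 3.1 uses products of eigenfunctions as test functions. This idea goes back to Payne, Pólya and Weinberger [PPW], and identities like (2.1) below are the "sum rules" of the spectral bootstrap [BH, KMP]. What we add is a splitting of the products by $\Gamma$, which makes the resulting inequality sharp on all the metrics $g_t$ at once.

In §4 we combine two classical tools. One is the link between clustered spectra and periodic geodesic flows [DG, Ze]. The other is the use of heat coefficients as in [T1], which was known to suffice when the first Chern class is proportional to the Kähler class (see [L]).

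## 1. § Homogeneous metrics on spheres

For $i\ge1$ the set $A_i$ has $d/2$ elements, and each $a\ge1$ belongs to $d/2$ of these sets. Define the matrix-valued quadratic maps

$$\Phi_i(x)=\frac1d\sum_{a=0}^{d-1}\chi_i(J_a)\,J_ax\otimes J_ax,\qquad x\in\mathbb R^N.\tag{1.1}$$

Matrices carry the Hilbert–Schmidt norm, and $I$ is the identity matrix.

**Lemma 1.1.** *We have*

$$\Phi_i(\gamma x)=\chi_i(\gamma)\Phi_i(x),\qquad J_ax\otimes J_ax=\sum_i\chi_i(J_a)\Phi_i(x),\qquad |\Phi_i(x)|^2=\frac{|x|^4}{d}.$$

*If $N=d$, then $\Phi_0(x)=|x|^2I/N$.*

*Proof.* The first two formulas are Fourier inversion on the abelian group $\Gamma/\{\pm1\}$. The vectors $J_ax$ are mutually orthogonal and have length $|x|$. Hence the $d$ tensors in (1.1) are mutually orthogonal and have norm $|x|^2$, which gives the third formula. If $N=d$ and $x\ne0$, the $J_ax$ form an orthogonal basis, which gives the last assertion. ∎

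For a map $u=(u_1,\dots,u_N)$ on a Riemannian manifold, let $G(u)$ be the matrix with entries $\langle du_\alpha,du_\beta\rangle$. At each point it is the push-forward of the dual metric by $du$. If $\Delta u=\lambda u$, the product rule gives

$$\Delta(u\otimes u)=2\lambda\,u\otimes u-2G(u).\tag{1.2}$$

**Proposition 1.2.** *On $(S^{N-1},g_t)$ the inclusion $x$ into $\mathbb R^N$ satisfies*

$$\Delta x=\lambda(t)x,\qquad \Delta\Phi_i=\mu_i(t)\Big(\Phi_i-\delta_{i0}\frac IN\Big).\tag{1.3}$$

*The number $\mu_i(t)$ is the least positive eigenvalue of type $i$, for $i\geq1$, and also for $i=0$ if $N>d$. The number $\lambda(t)$ is the least odd eigenvalue. Moreover,*

$$\Big(1-\frac dN\Big)\mu_0(t)+\sum_{i\ge1}\mu_i(t)=2d\,\lambda(t).\tag{1.4}$$

*Proof.* The volume form of $g_t$ is a constant multiple of the round one, and the $X_a$ are divergence free. If $\Delta_0$ is the round Laplacian, then

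$$\Delta=\Delta_h-\sum_{a\ge1}t_aX_a^2,\qquad \Delta_h=\Delta_0+\sum_{a\ge1}X_a^2.\tag{1.5}$$

Since $\Delta_0x=(N-1)x$ and $X_a^2x=-x$, the first formula in (1.3) follows. The dual metric is

$$G(x)=I-x\otimes x+\sum_{a\ge1}(t_a-1)J_ax\otimes J_ax .$$

Insert this into (1.2) and take the component of type $i$, using Lemma 1.1:

$$\Delta\Phi_i=\Big(2\lambda(t)+2-2\sum_{a\ge1}(t_a-1)\chi_i(J_a)\Big)\Phi_i-2\delta_{i0}I .$$

The bracket equals $2N+4\sum_{a\in A_i}(t_a-1)=\mu_i(t)$. This proves (1.3), and (1.4) follows by adding the numbers (0.2).

It remains to prove minimality. The operator (1.5) preserves the spherical harmonics of each degree $\ell$. On these, $\Delta_0=\ell(\ell+N-2)$ and

$$-\sum_a X_a^2\le\ell(\ell+d-2).$$

For $d=1$ the sum is empty. For $d=2$ the weights are at most $\ell$ in absolute value. For $d=4$ the spins are at most $\ell/2$. Consequently

$$\Delta_h\ge\ell(N-d)\quad\text{in degree }\ell .\tag{1.6}$$

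The flow of $X_a$ equals $J_a$ at time $\pi/2$ and $-1$ at time $\pi$. We treat the three kinds of functions in turn.

- An odd function has $\ell\ge1$ and only odd $X_a$-weights. So its Rayleigh quotient is at least $N-d+\sum t_a=\lambda(t)$.
- A function of type $i\ge1$ has $\ell\ge2$, and its $X_a$-weights are $\equiv2\pmod 4$ for $a\in A_i$. So its Rayleigh quotient is at least $\mu_i(t)$.
- Let $N>d$, so that $N\ge2d$. The invariant harmonics of degree 2 are spanned by the entries of $\Phi_0-I/N$, which do not all vanish, and they have eigenvalue $2N$. In degrees $\ell\ge4$, (1.6) gives the lower bound $4(N-d)\ge2N$. ∎

## 2. § Products of eigenfunctions

In this section $M$ has any dimension. Integrals are taken with respect to the Riemannian measure normalized to total mass 1.

**Lemma 2.1.** *If $u:M\to\mathbb R^N$ satisfies $\Delta u=\lambda u$, then*

$$\int|d(u\otimes u)|^2=2\lambda\int|u|^4-\frac12\int\big|d|u|^2\big|^2 .\tag{2.1}$$

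*Proof.* Pointwise,

$$\sum_{\alpha,\beta}|d(u_\alpha u_\beta)|^2=2|u|^2|du|^2+\tfrac12\big|d|u|^2\big|^2 .$$

Multiply the identity $\Delta|u|^2=2\lambda|u|^2-2|du|^2$ by $|u|^2$ and integrate. This gives

$$2\int|u|^2|du|^2=2\lambda\int|u|^4-\int\big|d|u|^2\big|^2 .$$

The two formulas together give (2.1). ∎

**Theorem 2.2.** *Let $\Gamma$ act isometrically on $M$. Let $\lambda$ be an eigenvalue on odd functions of multiplicity at least $N$, where $d$ divides $N$. Let $0<\mu_i\le\mu_i(M)$ for $0\le i\le d-1$. Then*

$$\Big(1-\frac dN\Big)\mu_0+\mu_1+\dots+\mu_{d-1}\le2d\lambda .\tag{2.2}$$

*If equality holds, there is an equivariant map $u:M\to S^{N-1}$ with $\Delta u=\lambda u$ and*

$$G(u)=\lambda\,u\otimes u-\frac12\sum_i\mu_i\Big(\Phi_i(u)-\delta_{i0}\frac IN\Big).\tag{2.3}$$

By Proposition 1.2, every metric $g_t$ attains equality in (2.2).

*Proof.* Up to equivalence, $\mathbb F$ is the only irreducible real representation of $\Gamma$ in which $-1$ acts as $-\mathrm{id}$. Thus the odd $\lambda$-eigenspace contains an invariant subspace orthogonally equivalent to $\mathbb F^k=\mathbb R^N$. A suitable orthogonal basis of this subspace gives a map $u:M\to\mathbb R^N$ with

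$$\Delta u=\lambda u,\qquad u\circ\gamma=\gamma u,\qquad\int u\otimes u=\frac IN .$$

Since $\int|u|^2=1$, the number $S=\int|u|^4$ is at least 1, with equality only if $|u|\equiv1$.

By Lemma 1.1, $u\otimes u=\sum_i\Phi_i(u)$, and the entries of $\Phi_i(u)$ have type $i$. The matrices

$$\Psi_i=\Phi_i(u)-\delta_{i0}I/N$$

have mean zero, and

$$\int|\Psi_i|^2=\frac Sd-\frac{\delta_{i0}}N .$$

Functions of different types are orthogonal for the Dirichlet form. Put $\bar\mu=\frac1d\sum_i\mu_i$. The variational principle gives

$$\int|d(u\otimes u)|^2=\sum_i\int|d\Psi_i|^2\ \ge\ \sum_i\mu_i\int|\Psi_i|^2=\bar\mu S-\frac{\mu_0}N .\tag{2.4}$$

Comparing with (2.1), we obtain

$$(\bar\mu-2\lambda)S+\frac12\int\big|d|u|^2\big|^2\le\frac{\mu_0}N .\tag{2.5}$$

Suppose the left side of (2.2) is at least $2d\lambda$. This says that $\bar\mu-2\lambda\ge\mu_0/N>0$. As $S\ge1$, inequality (2.5) then forces

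$$\bar\mu-2\lambda=\mu_0/N,\qquad S=1,$$

together with equality in (2.4). The first of these is equality in (2.2), so (2.2) always holds.

In the equality case, $S=1$ gives $|u|\equiv1$. Equality in (2.4) says that each entry of $\Psi_i$ is zero or an eigenfunction with eigenvalue $\mu_i$. Hence $\Delta(u\otimes u)=\sum_i\mu_i\Psi_i$, and (1.2) gives (2.3). ∎

## 3. § Isometry proofs on spheres

*Proof of Main Theorem 3.1.* Apply Theorem 2.2 with $\lambda=\lambda(t)$ and $\mu_i=\mu_i(t)$. If $N=d$, take instead $\mu_0=\mu_0(M)$. In that case $\mu_0$ drops out of (2.2), and by the last assertion of Lemma 1.1 it drops out of (2.3).

By (1.4), equality holds in (2.2). We obtain an equivariant map $u:M\to S^{N-1}$ satisfying (2.3).

By (1.2) and (1.3), the dual metric $G(x)$ of $g_t$ is given by the same expression (2.3), with $x$ in place of $u$. Therefore $du_p$ carries the dual metric of $M$ at $p$ to the dual metric of $g_t$ at $u(p)$.

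The dimensions agree, so $u$ is a local isometry. Since $M$ is closed and connected, $u$ is a covering. Since $N\ge3$, the sphere is simply connected, and $u$ is an isometry.

The final assertion of the theorem follows from Proposition 1.2. ∎

Near a homogeneous metric, the ordinary spectrum determines the equivariant data. This gives a rigidity statement that needs no curvature bound.

**Corollary 3.2.** *For each $t$ there are $\varepsilon>0$ and $\Lambda<\infty$ with the following property. Let $g$ be a $\Gamma$-invariant metric on $S^{N-1}$ with $e^{-\varepsilon}g_t\le g\le e^{\varepsilon}g_t$. If every eigenvalue of $g$ below $\Lambda$ is an eigenvalue of $g_t$, then $g$ is isometric to $g_t$.*

*Proof.* Choose $\Lambda$ larger than all the numbers (0.2). Apply the min-max principle separately to odd functions and to functions of each type. As $\varepsilon\to0$, the first $N$ odd eigenvalues of $g$ tend to $\lambda(t)$. Likewise, the least positive eigenvalue of type $i$ tends to $\mu_i(t)$ for each $i$ occurring in Main Theorem 3.1. Both limits are uniform in $g$.

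The spectrum of $g_t$ is discrete, so for small $\varepsilon$ these eigenvalues equal their limits. Main Theorem 3.1 now applies. ∎

For the round sphere, the symmetry can be replaced by an integral condition.

**Corollary 3.3.** *Let $\dim M=n\ge2$. Suppose the first positive eigenvalue is $n$, with multiplicity $n+1$, and the next eigenvalue is at least $2(n+1)$. Then $M$ is the unit sphere if and only if $\int f^3=0$ for every first eigenfunction $f$.*

*Proof.* The condition holds on the sphere. Conversely, polarization shows that a product of two first eigenfunctions is orthogonal to the first eigenspace.

Let $u$ consist of an orthogonal basis of that eigenspace, normalized as in §2. Then (2.4) holds with $d=1$, $N=n+1$ and $\mu_0=2N$. For $d=1$, the group action was used only to obtain (2.4) and the equivariance of $u$. The remaining steps in the proofs of Theorem 2.2 and Main Theorem 3.1 therefore apply unchanged. ∎

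## 4. § Complex projective spaces

The eigenvalues of $\mathbb{CP}^n$ are $4j(j+n)$, $j\ge0$. The spectrum of any manifold determines its dimension and the integrals

$$\operatorname{Vol}M,\qquad\int_Ms,\qquad a(M)=\int_M\big(5s^2-2|\mathrm{Ric}|^2+2|R|^2\big).\tag{4.1}$$

Here $s$ is the scalar curvature, the norms are tensor norms, and the measure is not normalized. We write $\bar s$ for the mean of $s$.

We use the following theorem of Bott, Samelson and Bérard-Bergery [B1, Theorem 7.37]. *If $\dim M\ge2$ and all geodesics from some point return to it at a common time, then $\pi_1(M)$ is finite and the ring $H^*(M;\mathbb Q)$ is generated by one element.*

**Lemma 4.1.** *If $M$ is isospectral to $\mathbb{CP}^n$, its geodesic flow at time $\pi$ is the identity. The group $\pi_1(M)$ is finite, and both $M$ and its universal cover have rational cohomology generated by one element.*

*Proof.* The first-order pseudodifferential operator $P=(\Delta+n^2)^{1/2}$ has principal symbol $|\xi|$, and its spectrum lies in $n+2\mathbb Z$. Hence $e^{i\pi P}=(-1)^n\,\mathrm{id}$.

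By Egorov's theorem, every principal symbol of order zero is then invariant under the geodesic flow at time $\pi$. So that map is the identity. The quoted theorem applies to $M$. It also applies to the universal cover, whose geodesics have the common period $\pi\,|\pi_1(M)|$. ∎

*Proof of Main Theorem 4.2.* Let $\omega$ be the Kähler form and $\varrho$ the Ricci form. Since $[\omega]\ne0$, Lemma 4.1 gives $b_2(M)=1$. Therefore

$$\varrho=\kappa\omega+\beta,$$

where $\beta$ is an exact real $(1,1)$-form and $\kappa=\bar s/2n$.

Let $b_1,\dots,b_n$ be the eigenvalues of $\beta$ with respect to $\omega$. Then

$$s-\bar s=2\sum b_j,\qquad|\mathrm{Ric}-\kappa g|^2=2\sum b_j^2 .$$

For $n\ge2$, Stokes' theorem gives $\int\beta\wedge\beta\wedge\omega^{n-2}=0$, which says that $\int(\sum b_j)^2=\int\sum b_j^2$. For $n=1$ this last equality is trivial. Thus

$$\int|\mathrm{Ric}-\kappa g|^2=\frac12\int(s-\bar s)^2 .\tag{4.2}$$

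By (4.1), $\bar s$ is the scalar curvature of $\mathbb{CP}^n$. Let $R_0$ be the tensor of constant holomorphic sectional curvature 4, built from the metric and complex structure of $M$. The inner product of $R_0$ with a Kähler curvature tensor is a fixed multiple of the scalar curvature of that tensor. So $\int\langle R-R_0,R_0\rangle=0$.

In the same way, $\mathrm{Ric}-\kappa g$ is $L^2$-orthogonal to $\kappa g$, and $s-\bar s$ is $L^2$-orthogonal to $\bar s$. The volumes agree, so (4.1) and (4.2) give

$$\begin{aligned}0=a(M)-a(\mathbb{CP}^n)&=\int\Big(5(s-\bar s)^2-2|\mathrm{Ric}-\kappa g|^2+2|R-R_0|^2\Big)\\&=\int\Big(4(s-\bar s)^2+2|R-R_0|^2\Big).\end{aligned}$$

Hence $R=R_0$, and the universal cover of $M$ is holomorphically isometric to $\mathbb{CP}^n$. Equality of the volumes shows that the covering is trivial. ∎

In real dimension four, the signature takes the place of the Kähler condition. We need three published results.

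- **(a)** If all geodesics are closed on a Riemannian manifold homeomorphic to a sphere of dimension at least 4, then they all have the same prime length (Radeschi and Wilking [RW]).
- **(b)** If all geodesics of an even-dimensional sphere are closed with prime length $\ell$, then its volume is that of the round sphere of radius $\ell/2\pi$ (Weinstein [W]). The proof uses only the integral cohomology of the sphere.
- **(c)** A closed oriented half-conformally flat Einstein 4-manifold of positive scalar curvature is homothetic to $S^4$ or $\mathbb{CP}^2$ (Hitchin; see [B2, Theorem 13.30]).

*Proof of Main Theorem 4.3.* By (4.1), $M$ has dimension 4, volume $\pi^2/2$ and $\bar s=24$. By Lemma 4.1, its universal cover $\widetilde M$ is compact and has $b_2\le1$.

Suppose first that $b_2(\widetilde M)=0$. Then $\widetilde M$ is a homotopy sphere, hence homeomorphic to $S^4$ by Freedman's theorem. Its Euler characteristic is 2, so $q=|\pi_1(M)|$ is 1 or 2.

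All geodesics of $\widetilde M$ therefore close at time $2\pi$. By (a), they have a common prime length $2\pi/j$, where $j$ is a positive integer. By (b),

$$\frac{\pi^2}2=\operatorname{Vol}M=\frac{8\pi^2}{3\,j^4q}.$$

This would give $j^4q=16/3$, which is impossible.

Hence $b_2(\widetilde M)=1$. A nontrivial deck transformation would have order 3, because $\chi(\widetilde M)=3$. It would act trivially on rational cohomology and so have Lefschetz number 3, contradicting the absence of fixed points. Thus $M$ is simply connected, and we may orient it to have signature 1.

Let $W=W^++W^-$ be the Weyl tensor and $E$ the trace-free Ricci tensor. In dimension four,

$$|R|^2=|W|^2+2|E|^2+\frac{s^2}6,\qquad|\mathrm{Ric}|^2=|E|^2+\frac{s^2}4 .$$

The signature formula gives $\int(|W^+|^2-|W^-|^2)=48\pi^2$. Substituting into (4.1), we find

$$a(M)=96\pi^2+\frac{29}6\,\bar s^{\,2}\operatorname{Vol}M+\int\Big(4|W^-|^2+2|E|^2+\frac{29}6(s-\bar s)^2\Big).$$

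The same formula holds on $\mathbb{CP}^2$, where the last integral is zero. It must therefore be zero on $M$. So $M$ is half-conformally flat and Einstein, with $s=24$ and $b_2=1$. By (c), it is isometric to $\mathbb{CP}^2$. ∎

## 5. § The Striking Examples

The homogeneous members of the pairs in [Sz] are the geodesic spheres of quaternionic hyperbolic space. Up to scale, the sphere of radius $r$ carries the metric $g_t$ with

$$t_1=t_2=t_3=\cosh^{-2}r .$$

The result of [AS] excludes the particular partners proposed in [Sz]. Main Theorem 3.1 excludes every partner that is compatible with $Q_8$, in the following sense.

**Corollary 5.1.** *Let $\Sigma$ be such a geodesic sphere, or more generally any $(S^{4k-1},g_t)$. Let $Q_8$ act isometrically on a manifold $M$. Suppose that, for every subgroup $H\subset Q_8$, the Laplacians of $M$ and $\Sigma$ are isospectral on $H$-invariant functions. Then $M$ is isometric to $\Sigma$, and in particular it is homogeneous.*

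*Proof.* The trivial subgroup gives $\dim M=4k-1$. Comparing it with $\{\pm1\}$ gives the spectrum on odd functions. The group $Q_8$ gives the spectrum of type 0. The three cyclic subgroups of order 4 then give the spectra of types 1, 2 and 3. Main Theorem 3.1 applies, after rescaling both metrics by the same factor if necessary. ∎

## References

[AS] T. Arias-Marco, D. Schueth, *Local symmetry of harmonic spaces as determined by the spectra of small geodesic spheres*, Geom. Funct. Anal. 22 (2012); arXiv:1001.1611.

[B1] A. Besse, *Manifolds all of whose geodesics are closed*, Springer, 1978.

[B2] A. Besse, *Einstein manifolds*, Springer, 1987.

[BH] J. Bonifacio, K. Hinterbichler, *Bootstrap bounds on closed Einstein manifolds*, J. High Energy Phys. (2020).

[BLP] R. Bettiol, E. Lauret, P. Piccione, *The first eigenvalue of a homogeneous CROSS*, J. Geom. Anal. 32 (2022).

[CV] Y. Colin de Verdière, *Construction de laplaciens dont une partie finie du spectre est donnée*, Ann. Sci. École Norm. Sup. 20 (1987).

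[DG] J. Duistermaat, V. Guillemin, *The spectrum of positive elliptic operators and periodic bicharacteristics*, Invent. Math. 29 (1975).

[G] C. Gordon, *Isospectral deformations of metrics on spheres*, Invent. Math. 145 (2001).

[KMP] P. Kravchuk, D. Mazáč, S. Pal, *Automorphic spectra and the conformal bootstrap*, Commun. Amer. Math. Soc. 4 (2024).

[L] P. Li, *The spectral rigidity of complex projective spaces, revisited*, Math. Z. 290 (2018).

[PPW] L. Payne, G. Pólya, H. Weinberger, *On the ratio of consecutive eigenvalues*, J. Math. and Phys. 35 (1956).

[RW] M. Radeschi, B. Wilking, *On the Berger conjecture for manifolds all of whose geodesics are closed*, Invent. Math. 210 (2017).

[Sch] D. Schueth, *Isospectral metrics on five-dimensional spheres*, J. Differential Geom. 58 (2001).

[Sz] Z. I. Szabó, *Isospectral pairs of metrics on balls, spheres, and other manifolds with different local geometries*, Ann. of Math. 154 (2001); arXiv:math/0011033.

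[T1] S. Tanno, *Eigenvalues of the Laplacian of Riemannian manifolds*, Tôhoku Math. J. 25 (1973).

[T2] S. Tanno, *A characterization of the canonical spheres by the spectrum*, Math. Z. 175 (1980).

[W] A. Weinstein, *On the volume of manifolds all of whose geodesics are closed*, J. Differential Geom. 9 (1974).

[Ze] S. Zelditch, *Maximally degenerate Laplacians*, Ann. Inst. Fourier 46 (1996).

[Zi] W. Ziller, *Homogeneous Einstein metrics on spheres and projective spaces*, Math. Ann. 259 (1982).
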